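\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[2]{\medskip\noindent{\tt Step~#1.} {\it #2}}

\begin{document}

\title[The Jacobian equation with data of arbitrary sign]
{The Dirichlet problem for the Jacobian equation with H\"older data of arbitrary sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in any smooth bounded domain $\Omega\subset\R^n$, $n\geq2$, the equation $\det\nabla u=f$ has a solution of class $C^{1,\beta}$ equal to the identity on $\partial\Omega$ whenever $f$ is H\"older continuous and $\int_\Omega f=|\Omega|$. No assumption is made on the sign of $f$. Classical solutions were previously known to exist for positive H\"older data (Dacorogna--Moser) and for $C^1$ data of arbitrary sign (Cupini--Dacorogna--Kneuss). We also show that a change of sign costs regularity. For Lipschitz data in the plane we find the exact threshold: one can always solve in $C^{1,\beta}$ if $\beta<1/2$, and in general one cannot, even locally, if $\beta>1/2$. Finally, every function in $\mathrm{BMO}$ is shown to be, on bounded sets, the distributional Jacobian of a map which is H\"older continuous of every order less than one.

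The existence proofs extend the datum to the upper half-space and return to the boundary through vertical shifts, each shift being compensated by a small change of variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

In 1965, J.~Moser \cite{Mo} showed that the total volume is the only invariant of a volume form on a closed connected manifold. Twenty-five years later, B.~Dacorogna and J.~Moser \cite{DM} gave this principle its standard form for a smooth bounded domain $\Omega\subset\R^n$. If $\alpha\in(0,1)$ and $f\in C^{0,\alpha}(\Ob)$ is positive with $\int_\Omega f=|\Omega|$, then the equation
\begin{equation}\label{jac}
\det\nabla u=f
\end{equation}
has a solution $u\in C^{1,\alpha}(\Ob,\R^n)$ which is the identity on $\partial\Omega$. The purpose of this paper is to find out what remains of this theorem when positivity is dropped.

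Throughout, $n\geq2$, all data are real-valued, and a domain is a connected open set. For a function $g$ and a $C^1$ map $\Phi$ we write
\[
\Phi^*g:=(g\circ\Phi)\det\nabla\Phi .
\]

Where $f$ vanishes, the linearization of \eqref{jac} degenerates and Schauder theory is unavailable. One may still integrate along lines and take $u(x)=\big(\int_0^{x_1}f(\tau,x')\,d\tau,\,x'\big)$, but this map is no smoother than $f$ in $x'=(x_2,\dots,x_n)$. Accordingly, the existence theorem without a sign hypothesis, due to G.~Cupini, B.~Dacorogna and O.~Kneuss \cite{CDK} (see also \cite{CsDK}), assumes $f\in C^k$ with $k\geq1$ and gives $u\in C^k$, in domains diffeomorphic to a ball. This leaves two questions which, to our knowledge, have remained open even locally. Is \eqref{jac} solvable for H\"older data of arbitrary sign? How much regularity can the solution gain over the datum? Our first theorem answers the former.

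\begin{theorem}\label{T1}
Let $\Omega\subset\R^n$ be a bounded domain with $C^\infty$ boundary. Suppose that $\alpha\in(0,1]$ and $\beta\in(0,1)$ satisfy
\begin{equation}\label{ab}
\beta+\frac{n+1}{2}\cdot\frac{\beta}{1+\beta}<\alpha .
\end{equation}
Then for every $f\in C^{0,\alpha}(\Ob)$ with $\int_\Omega f=|\Omega|$ the Dirichlet problem
\begin{equation}\label{dir}
\left\{
\begin{array}{l}
u\in C^{1,\beta}(\Ob,\R^n),\\[2pt]
\det\nabla u=f\ \text{ in }\Omega,\\[2pt]
u(x)=x\ \text{ for }x\in\partial\Omega,
\end{array}\right.
\end{equation}
has a solution.
\end{theorem}

The condition on the integral is necessary, and $\beta=2\alpha/(n+3)$ always satisfies \eqref{ab}. Unlike in the positive case, one cannot in general take $\beta=\alpha$.

\begin{theorem}\label{T2}
For each $\alpha\in(0,1]$ there is a compactly supported $f\in C^{0,\alpha}(\R^2)$, of class $C^1$ if $\alpha=1$, such that \eqref{jac} has no solution of class $C^{1,\beta}$ with $\beta>\alpha/2$ in any neighborhood of the origin.
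\end{theorem}

When $n=2$ and $\alpha=1$, condition \eqref{ab} reads $\beta<1/2$. The datum in Theorem~\ref{T2} can be translated, and then modified away from the bad point so as to have a prescribed integral. Hence the two theorems match in this case.

\begin{corollary}\label{C1}
Let $\Omega\subset\R^2$ be a smooth bounded domain. If $0<\beta<1/2$, then \eqref{dir} is solvable for every Lipschitz $f$ with $\int_\Omega f=|\Omega|$. There is $f\in C^1(\Ob)$ with $\int_\Omega f=|\Omega|$ for which \eqref{dir} is not solvable for any $\beta>1/2$.
\end{corollary}

We do not decide the endpoint $\beta=1/2$, nor do we find the optimal exponent when $\alpha<1$ or $n\geq3$.

The construction behind Theorem~\ref{T1} sees the datum only through its mean oscillations,
\[
\osc(f;t):=\sup_{\ell(Q)\leq t}\frac1{|Q|}\int_Q|f-f_Q|,
\]
where $Q$ runs over cubes, $\ell(Q)$ is the side-length, and $f_Q$ is the average of $f$ on $Q$. It therefore applies well below the H\"older scale. If $u^1$ is continuous and $u^2,\dots,u^n$ are of class $C^1$, the distributional Jacobian of $u$ is given by
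\begin{equation}\label{Det}
\la\mathrm{Det}\,\nabla u,\varphi\ra:=-\int u^1\det(\nabla\varphi,\nabla u^2,\dots,\nabla u^n),\qquad\varphi\in C^\infty_c .
\end{equation}

\begin{theorem}\label{T3}
Let $O\subset\R^n$ be a bounded open set and let $f\in\mathrm{BMO}(\R^n)$.
\begin{enumerate}
\item[(a)] There is a map $u:O\to\R^n$ with $u^2,\dots,u^n\in C^1(O)$ such that $\mathrm{Det}\,\nabla u=f$ in $O$ and
\begin{equation}\label{loglip}
|u(x)-u(y)|\leq C|x-y|\ln^{n+3}\big(e+|x-y|^{-1}\big),\qquad x,y\in O .
\end{equation}
\item[(b)] If $\osc(f;t)=O(|\ln t|^{-q})$ as $t\to0^+$ for some $q>n+3$, then there is $u\in C^1(O,\R^n)$ with $\det\nabla u=f$ a.e.\ in $O$.
\end{enumerate}
\end{theorem}

A related scheme appears in the work of J.~M.~Martell, D.~Mitrea, I.~Mitrea and M.~Mitrea \cite{MMMM} on the $\mathrm{BMO}$-Dirichlet problem. There, real-variable statements about a rough function are proved by extending it to the upper half-space, bounding the derivatives of the extension at height $t$ by mean oscillations, and returning to the boundary through vertical shifts (see Proposition~3.1 and Theorem~1.5 there). Our estimate \eqref{bloch} is modeled on their derivative bound, with the Poisson kernel replaced by a compactly supported kernel that has a discrete semigroup property. The slice at height $r$ is then an average of translates of the slice at height $r/2$. The new point is that this average can be replaced by a \emph{single} diffeomorphism close to the identity, at the price of an error whose integrals along a given family of curves are very small. After summing over all scales, integration along curves gains transversal regularity.

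We close with some comments on the literature. For continuous positive data, T.~Rivi\`ere and D.~Ye \cite{RY} found solutions which are H\"older continuous of every order less than one. Theorem~\ref{T3}(a) reaches this regularity with neither continuity nor a sign, though without boundary conditions. The logarithm in \eqref{loglip} cannot be removed altogether, because there are bounded data without Lipschitz solutions \cite{Ta}. Continuity alone is not enough in part (b), by \cite{BK,Mc}. Smooth compactly supported data in the plane are treated in \cite{Ja}. The lack of a method for constructing solutions with rough data is discussed in \cite{GKL} in connection with the surjectivity question of \cite{CLMS}, which has recently been answered in the negative \cite{HJ}.

Several of our tools have precedents. The reduction to data with positive integrals along a family of curves follows the strategy used in \cite{CDK} for rays in a ball. Smoothing by integration along random curves is familiar from regularization by noise \cite{Da,CG}, where the curves are far from $C^1$. G.~Kozma and A.~Olevski\u{\i} \cite{KO} derandomized a random homeomorphism by discrepancy theory in their work on Luzin's problem. Lemma~\ref{bal} is a version of the self-balancing walk of R.~Alweiss, Y.~Liu and M.~Sawhney \cite{ALS}.

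Section~\ref{S2} contains background material. The change of variables is constructed in \S\ref{S3}, Theorems~\ref{T1} and~\ref{T3} are proved in \S\ref{S4}, and Theorem~\ref{T2} is proved in \S\ref{S5}.

\section{Background material and auxiliary results}\label{S2}

For $\theta\in\R^n$ set $\xi(\theta):=(\cos2\pi\theta_1,\dots,\cos2\pi\theta_n)$. Call $\Upsilon:(0,\infty)\to(0,\infty)$ \emph{admissible} if $\Upsilon(t)$ is nondecreasing and $\Upsilon(t)/t$ is nonincreasing.

\begin{lemma}\label{ext}
There is $P\in C_c^\infty(\R^n)$ with $P\geq0$ and $\int P=1$ such that, with $P_t:=t^{-n}P(\cdot/t)$, the extension $U(x,t):=(P_t*f)(x)$ of any $f\in L^1_{\rm loc}(\R^n)$ satisfies
\begin{equation}\label{semi}
U(x,t)=\int_{[0,1]^n}U\big(x+t\xi(\theta),t/2\big)\,d\theta .
\end{equation}
If $\osc(f;\cdot)\leq\Upsilon$ with $\Upsilon$ admissible, then
\begin{equation}\label{bloch}
t\,|\partial_tU(x,t)|+t^l|\nabla_x^lU(x,t)|\leq C_l\Upsilon(t),\qquad l\geq1 .
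\end{equation}
\end{lemma}

\begin{proof}
Let $P$ be the law of $\sum_{j\geq0}2^{-j}\xi(\theta^{j})$, where the $\theta^j$ are independent and uniform on $[0,1]^n$. It is even and supported in $[-2,2]^n$, and separating the term $j=0$ gives \eqref{semi}. Its Fourier transform at $\zeta$ is $\prod_{j\geq0}\prod_{i=1}^nJ_0(2^{-j}\zeta_i)$. The Bessel function satisfies $|J_0(\tau)|\leq\min\{1,C|\tau|^{-1/2}\}$, so this product decays rapidly and $P$ is smooth. The kernels $t\partial_tP_t$ and $t^l\nabla^lP_t$ have integral zero, are bounded by $C_lt^{-n}$, and are supported in a cube of side $4t$. Since $\Upsilon(4t)\leq4\Upsilon(t)$, we get \eqref{bloch}.
\end{proof}

The next lemma selects one value from each of $N$ mean-zero families so that all partial sums, tested against a given set, have size $\ln N$ rather than $\sqrt N$.

\begin{lemma}\label{bal}
Let $\mathcal K$ be a subset of the closed unit ball of a real Hilbert space $H$. Suppose that $\mathcal K_0\subset\mathcal K$ has $M$ elements and that each point of $\mathcal K$ is within $1/N$ of $\mathcal K_0$. If $v_1,\dots,v_N:[0,1]^n\to\mathcal K$ are continuous and have integral zero, then there are $\omega_1,\dots,\omega_N\in[0,1]^n$ such that
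\[
\Big|\Big\la\sum_{j\leq i}v_j(\omega_j),\varphi\Big\ra\Big|\leq c:=16\ln(4MN),\qquad 1\leq i\leq N,\quad\varphi\in\mathcal K .
\]
\end{lemma}

\begin{proof}
Let $W_i$ denote the partial sums, with $W_0=0$, and let $E_i$ be the event that $|\la W_j,\varphi\ra|\leq c/2$ for all $0\leq j\leq i$ and $\varphi\in\mathcal K_0$. Since $\|W_i\|\leq N$, on $E_i$ we have $|\la W_i,\varphi\ra|\leq c$ for all $\varphi\in\mathcal K$. Choose the $\omega_i$ successively at random. On $E_i$, give $\omega_{i+1}$ the probability density $1-\la W_i,v_{i+1}(\cdot)\ra/c$. Off $E_i$, let it be uniform. We claim that
\begin{equation}\label{subg}
\E\big[\mathbf 1_{E_{i-1}}e^{\la z,W_i\ra}\big]\leq e^{c\|z\|^2},\qquad z\in H .
\end{equation}
This is clear for $i=0$. Assume it for $i$ and set $\Lambda(z):=\ln\int e^{\la z,v_{i+1}(\omega)\ra}d\omega$. Then $\Lambda(0)=0$, $\nabla\Lambda(0)=0$, and $0\leq\nabla^2\Lambda\leq I$, because the Hessian is the covariance of a random vector in the unit ball. Hence $b:=\nabla\Lambda(z)$ satisfies $\Lambda(z)\leq\la z,b\ra$ and $\|b\|^2\leq\la z,b\ra$. Consequently,
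\begin{align*}
\E\big[\mathbf 1_{E_i}e^{\la z,W_{i+1}\ra}\big]
&=e^{\Lambda(z)}\,\E\big[\mathbf 1_{E_i}e^{\la z,W_i\ra}(1-\la b,W_i\ra/c)\big]
\leq e^{\Lambda(z)}\,\E\big[\mathbf 1_{E_{i-1}}e^{\la z-b/c,W_i\ra}\big]\\
&\leq\exp\big(\Lambda(z)+c\|z\|^2-2\la z,b\ra+\|b\|^2/c\big)\leq e^{c\|z\|^2}.
\end{align*}
This proves \eqref{subg}. Taking $z=\pm\varphi/4$ with $\varphi\in\mathcal K_0$, we see that $E_{i-1}\setminus E_i$ has probability at most $2Me^{-c/16}=1/(2N)$. Thus $E_N$ is not empty.
\end{proof}

We use two known results about positive densities. The first is the Dacorogna--Moser theorem with control of the support, due to P.~Teixeira \cite{Te}.

\begin{theorem}\label{teix}
Let $B$ be a ball, $\gamma\in(0,1)$, and let $g\in C^{0,\gamma}(\overline B)$ be positive and equal to $1$ near $\partial B$, with $\int_Bg=|B|$. Then there is a $C^{1,\gamma}$ diffeomorphism $\Psi$ of $\overline B$, equal to the identity near $\partial B$, with $\det\nabla\Psi=g$.
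\end{theorem}

The second is Moser's theorem \cite{Mo}, whose proof we recall in the form we need.

\begin{lemma}\label{moser}
Let $O$ be a smooth bounded domain and let $\Sigma$ be the union of $\partial O$ and finitely many disjoint closed smooth hypersurfaces in $O$. Suppose that $\varrho_0,\varrho_1\in C^\infty(\overline O)$ are positive and have equal integrals over each component of $O\setminus\Sigma$. Then $\Psi^*\varrho_0=\varrho_1$ for some smooth diffeomorphism $\Psi$ of $\overline O$ which is the identity on $\Sigma$ and on each component where $\varrho_0\equiv\varrho_1$.
\end{lemma}

\begin{proof}
There is a smooth field $V$ with $\dv V=\varrho_1-\varrho_0$ which vanishes on $\Sigma$ and on the components just mentioned. Indeed, solve near $\Sigma$ by integrating along normals, and cut off. In each component the remainder has compact support and integral zero, so it is the divergence of a compactly supported field. Let $\Psi$ be the time-one map of $V/((1-t)\varrho_1+t\varrho_0)$.
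\end{proof}

In a general domain, the rays of a ball are replaced by the orbits of the following field.

\begin{lemma}\label{field}
Let $\Omega$ be as in Theorem~\ref{T1} and let $B'\subset\Omega$ be an open ball. There are a smooth function $s$ on $\R^n$, positive in $\Omega$, negative off $\Ob$ and constant near infinity, and a smooth vector field $X$, with the following properties.
\begin{enumerate}
\item[(i)] $X$ has finitely many zeros in $\Ob$, all in $B'$, and $\dv X>0$ at each of them. Elsewhere in $\Ob$ one has $X\cdot\nabla s<0$.
\item[(ii)] The flow $\Gamma_\tau$ of $-X$ maps $\Ob$ into itself for $\tau\geq0$. The time spent by an orbit in $\Ob$ outside a given neighborhood of the zeros is bounded independently of the orbit.
\item[(iii)] $\|\Gamma_\tau^*h\|_{C^l(\Ob)}\leq Ce^{-\tau/4}\|h\|_{C^l(\Ob)}$ for $\tau\geq0$ and $l=0,1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Omega$ is connected, it has a defining function $s$ which is a Morse function on $\Ob$ with no local minimum in $\Omega$ \cite[Theorem~8.1]{Mi}. A compactly supported diffeomorphism of $\Omega$ moves the critical points into $B'$. Near each of them there are coordinates in which $s=\text{const}-\sum_{i\leq j}y_i^2+\sum_{i>j}y_i^2$ with $j\geq1$. There we set $X:=\sum_{i\leq j}y_i\partial_i-\ve\sum_{i>j}y_i\partial_i$ with $\ve:=1/(8n)$, and we patch these fields with $-\nabla s$. This gives (i), with $\dv X>1/2$ near the zeros. Property (ii) follows from (i) and the boundedness of $s$.

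Take a Riemannian metric which is Euclidean in the above coordinates. Near the zeros the flow of $-X$ expands lengths at rate at most $\ve$, so (ii) gives $|\nabla\Gamma_\tau|\leq Ce^{\ve\tau}$. Duhamel's formula then gives $|\nabla^2\Gamma_\tau|\leq C\int_0^\tau e^{\ve(\tau-\sigma)}e^{2\ve\sigma}d\sigma\leq Ce^{2\ve\tau}$. Finally,
$\det\nabla\Gamma_\tau=\exp\big(-\int_0^\tau(\dv X)\circ\Gamma_\sigma\,d\sigma\big)\leq Ce^{-\tau/2}$,
and the derivatives of order $l=1,2$ of the exponent are $O(e^{l\ve\tau})$. This proves (iii).
\end{proof}

\section{A change of variables adapted to a rough density}\label{S3}

Fix a smooth function $s$ on $\R^n$ whose derivatives of positive order are bounded. Fix also finitely many smooth diffeomorphisms $\kappa_\nu$ from open sets $V_\nu\subset\R\times\R^{n-1}$ onto open subsets of $\R^n$, with $s(\kappa_\nu(\sigma,y))=\sigma$, and functions $\zeta_\nu\in C_c^\infty(V_\nu)$. Define
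\begin{equation}\label{Inu}
I_\nu g(\sigma,y):=\int_0^\sigma\zeta_\nu(\tau,y)\,g(\kappa_\nu(\tau,y))\,d\tau,\qquad\sigma\geq0,\quad y\in\R^{n-1}.
\end{equation}
Suppose that $\osc(f;\cdot)\leq\Upsilon$ with $\Upsilon$ admissible. With $U$ as in Lemma~\ref{ext}, put
\[
r_k:=2^{-k},\qquad f_k:=U(\cdot,r_k),\qquad M_k:=1+\sum_{j=0}^k\Upsilon(r_j).
\]
Finally, let $\eta_k\in(0,1]$ be a summable sequence such that $w_k:=r_k/\eta_k$ is eventually nonincreasing and at most $1$.

\begin{proposition}\label{main}
For every large $k_0$ there are smooth diffeomorphisms $\Phi_k$ of $\R^n$, $k\geq k_0$, equal to the identity on $\{s\leq0\}$, with $\Phi_{k_0}=\mathrm{id}$ and
\begin{equation}\label{incr}
|\nabla^l(\Phi_{k+1}-\Phi_k)|\leq C_l\,\eta_kw_k^{1-l},\qquad l\geq0,
\end{equation}
such that for each $\nu$ one can write $I_\nu(\Phi_{k+1}^*f_{k+1}-\Phi_k^*f_k)=A_k+B_k$, where
\begin{equation}\label{AB}
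|\nabla^lA_k|\leq Ck\,\Upsilon(r_k)\,\eta_k^{-(n+1)/2}r_k^{1-l},\qquad
|\nabla^lB_k|\leq Ck\,M_k\,\eta_kw_k^{1-l},\qquad l=0,1,2 .
\end{equation}
The constants do not depend on $k$ or $k_0$. The maps $\Phi_k$ converge in $C^1$ to a diffeomorphism $\Phi$.
\end{proposition}

\begin{proof}
For large $k_0$, \eqref{incr} gives $|\nabla\Phi_k-I|\leq1/2$, so these maps and their limit are diffeomorphisms. Suppose that $\Phi_k$ has been constructed, and drop the index $k$ from $r,w,\eta,M$. By \eqref{incr},
\begin{equation}\label{Phik}
|\nabla^l\Phi_k|\leq C_lw^{1-l},\qquad l\geq1 .
\end{equation}

\step{1}{A random perturbation.}
Take $\chi\in C_c^\infty((-1,1)^n)$ equal to $1$ near $[-\frac12,\frac12]^n$, and set $\chi_m(x):=\chi(x/w-m)$ for $m\in\mathbb Z^n$. Take a smooth $\vartheta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For parameters $\omega_m\in[0,1]^n$ define
\[
\Theta:=\sum_m\omega_m\chi_m,\qquad h:=r\,\vartheta(s/w)\,\xi(\Theta),\qquad
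G:=(\Phi_k+h)^*f_{k+1}-\Phi_k^*f_k .
\]
We shall set $\Phi_{k+1}:=\Phi_k+h$. Whatever the parameters, $|\nabla^lh|\leq C_lrw^{-l}$, which is \eqref{incr}.

Regard the $\omega_m$ as independent uniform random variables. We claim that
\begin{equation}\label{mean0}
\E\,G=0\quad\text{on }\{s>w\}.
\end{equation}
Given $x$ in this set, pick $m$ with $\chi_m=1$ near $x$, and integrate in $\omega_m$ only. Then $\Theta(x)$ is uniform modulo $\mathbb Z^n$, while $\nabla\Theta(x)$ does not depend on $\omega_m$. The $j$-th row of $\nabla h(x)$ is $-2\pi r\sin(2\pi\Theta_j)\nabla\Theta_j$. Hence each term in the expansion of $\det(\nabla\Phi_k+\nabla h)$ by rows, other than $\det\nabla\Phi_k$, is odd in some $\Theta_j(x)$. Since $f_{k+1}(\Phi_k+r\xi(\Theta))$ is even in every $\Theta_j(x)$, these terms contribute nothing. By \eqref{semi}, the remaining term has mean $\Phi_k^*f_k(x)$.

\step{2}{Size estimates.}
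Put $\bar f:=U(\cdot,w)$, $J:=\det\nabla\Phi_k$ and $J_h:=\det\nabla(\Phi_k+h)$. Then $G=G'+G''$, where
\begin{align*}
G'&:=\big(f_{k+1}\circ(\Phi_k+h)-f_k\circ\Phi_k\big)J_h+\big((f_k-\bar f)\circ\Phi_k\big)(J_h-J),\\
G''&:=(\bar f\circ\Phi_k)(J_h-J).
\end{align*}
Only a fixed bounded neighborhood of $\bigcup_\nu\kappa_\nu(\supp\zeta_\nu)$ matters below. On it,
\begin{equation}\label{size}
|\nabla^lG'|\leq C_l\Upsilon(r)r^{-l},\qquad|\nabla^lG''|\leq C_lM\eta w^{-l},\qquad l\geq0 .
\end{equation}
Indeed, $|\nabla^l(J_h-J)|\leq C_l\eta w^{-l}$. By \eqref{bloch} and admissibility, we have $|\bar f|\leq CM$ on bounded sets, $|\nabla^l\bar f|\leq C_lw^{-l}$ for $l\geq1$, $|\nabla^l(f_k-\bar f)|\leq C_l\eta^{-1}\Upsilon(r)r^{-l}$ for $l\geq0$, and $|f_{k+1}\circ(\Phi_k+h)-f_k\circ\Phi_k|\leq C\Upsilon(r)$. Now \eqref{size} follows from \eqref{bloch}, \eqref{Phik} and the chain rule. The derivatives of $h$ in $\omega_m$ obey the same bounds as $h$, so the first derivatives of $G'$ and $G''$ in $\omega_m$ also satisfy \eqref{size}.

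We take $A_k:=I_\nu G'$ and $B_k:=I_\nu G''$. Derivatives which involve $\partial_\sigma$ satisfy \eqref{AB} by \eqref{Inu} and \eqref{size}. Setting
\[
a:=\Upsilon(r)\,w\,\eta^{-(n-1)/2}=\Upsilon(r)\,r\,\eta^{-(n+1)/2},\qquad b:=M\eta w,
\]
it remains to choose the parameters so that
\begin{equation}\label{goal}
|\nabla_y^lI_\nu G'|\leq Ckar^{-l},\qquad|\nabla_y^lI_\nu G''|\leq Ckbw^{-l},\qquad l=0,1,2 .
\end{equation}

\step{3}{Reduction to independent terms.}
Divide $\mathbb Z^n$ into its $2^n$ classes modulo $2\mathbb Z^n$. Within a class, the $\chi_m$ have disjoint supports. For $0\leq j\leq2^n$ let $G'_j,G''_j$ be the averages of $G',G''$ over the parameters of all classes after the $j$-th. They satisfy \eqref{size} as well.

By \eqref{mean0}, $G'_0+G''_0$ vanishes on $\{s>w\}$. We may therefore subtract $\vartheta(s/w-1)G'_0$ from $G'$ and $\vartheta(s/w-1)G''_0$ from $G''$ without changing $G$ or \eqref{size}. We use this modified splitting from now on, also in the definition of $A_k$ and $B_k$. Then $G'_0$ and $G''_0$ are supported in $\{s\leq2w\}$, so they satisfy \eqref{goal}.

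Suppose that the parameters of the first $j-1$ classes have been fixed. Then
\[
G'_j-G'_{j-1}=\sum_mD'_m,\qquad G''_j-G''_{j-1}=\sum_mD''_m,
\]
where $m$ runs over the $j$-th class. The functions $D'_m,D''_m$ are supported in $\supp\chi_m$, depend on no free parameter except $\omega_m$, and have mean zero in $\omega_m$. Together with their first derivatives in $\omega_m$, they satisfy \eqref{size}. It suffices to choose these $\omega_m$ so that the two sums satisfy \eqref{goal}. Only $N\leq Cr^{-n}$ indices are relevant, and we list them in order of increasing $s(wm)$.

\step{4}{Balancing.}
Let $p_{m,\nu}(y):=I_\nu D'_m(\infty,y)$ and $q_{m,\nu}(y):=I_\nu D''_m(\infty,y)$. In these integrals $|\tau-s(wm)|\leq Cw$, and $y$ is confined to a set of diameter at most $Cw$. Hence $|\nabla^lp_{m,\nu}|\leq C_lw\Upsilon(r)r^{-l}$ and $|\nabla^lq_{m,\nu}|\leq C_lbw^{-l}$. Let $H_\lambda$ be the Sobolev space $H^{n+3}(\R^{n-1})$ with the norm $\|g(\lambda\,\cdot)\|_{H^{n+3}}$. Since $w/r=1/\eta$, we get
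\[
\|p_{m,\nu}\|_{H_r}\leq Ca,\qquad\|q_{m,\nu}\|_{H_w}\leq Cb,
\]
and likewise for the derivatives in $\omega_m$. Thus, for a small constant $c_0>0$,
\[
v_m(\omega_m):=c_0\big(p_{m,\nu}/a,\ q_{m,\nu}/b\big)_\nu
\]
is a $1$-Lipschitz map with mean zero into the unit ball of $H:=\bigoplus_\nu(H_r\oplus H_w)$.

For $c_0$ small and $|\gamma|\leq2$, Sobolev's embedding shows that the functionals $g\mapsto c_0\lambda^{|\gamma|}\partial^\gamma g(y)$ lie in the unit ball of $H_\lambda$ and are $(1/\lambda)$-Lipschitz in $y$. Let $\mathcal K\subset H$ consist of all the values of the $v_m$, together with these functionals on each summand, for $y$ in a fixed ball containing the projections of the sets $\supp\zeta_\nu$. Then $\mathcal K$ has a $(1/N)$-net with at most $Cr^{-C}$ points. Since $\ln(1/r)\leq k$, Lemma~\ref{bal} provides parameters such that, for every initial segment $\mathcal S$ of our list,
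\begin{equation}\label{prefix}
\Big|\nabla^l\sum_{m\in\mathcal S}p_{m,\nu}\Big|\leq Ckar^{-l},\qquad
\Big|\nabla^l\sum_{m\in\mathcal S}q_{m,\nu}\Big|\leq Ckbw^{-l},\qquad l=0,1,2 .
\end{equation}

Now fix $(\sigma,y)$. The indices with $s(wm)<\sigma-Cw$ form an initial segment, and for them $I_\nu D'_m(\sigma,\cdot)=p_{m,\nu}$. Those with $s(wm)>\sigma+Cw$ contribute nothing. Of the remaining indices only boundedly many contribute at $(\sigma,y)$, and each adds at most $Cw\Upsilon(r)r^{-l}\leq Car^{-l}$ to the $l$-th derivative in $y$. The same reasoning applies to $D''_m$. Hence \eqref{prefix} gives \eqref{goal} for the two sums, which completes the proof.
\end{proof}

\begin{corollary}\label{hold}
Assume \eqref{ab}, let $f\in C^{0,\alpha}(\R^n)$ be bounded, and let $\ve>0$. There are a smooth function $g$ and a $C^{1,\beta}$ diffeomorphism $\Phi$ of $\R^n$, equal to the identity on $\{s\leq0\}$, such that
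\[
\|g-f\|_\infty+\|\Phi-\mathrm{id}\|_{C^{1,\beta}}+\max_\nu\|I_\nu(\Phi^*f-g)\|_{C^{1,\beta}}<\ve .
\]
\end{corollary}

\begin{proof}
Pick $\gamma>\beta$ such that $\delta:=\alpha-\beta-\frac{(n+1)\gamma}{2(1+\gamma)}>0$. Apply Proposition~\ref{main} with $\Upsilon(t)=Ct^\alpha$ and $\eta_k=r_k^{\gamma/(1+\gamma)}$, so that $\eta_k=w_k^\gamma$ and $M_k\leq C$. By interpolation,
\[
\|\Phi_{k+1}-\Phi_k\|_{C^{1,\beta}}+\|B_k\|_{C^{1,\beta}}\leq Ckw_k^{\gamma-\beta},\qquad\|A_k\|_{C^{1,\beta}}\leq Ckr_k^\delta .
\]
These bounds are summable, and $\Phi_k^*f_k\to\Phi^*f$ uniformly. Take $g:=f_{k_0}$ with $k_0$ large.
\end{proof}

\section{Proofs of Theorems~\ref{T1} and \ref{T3}}\label{S4}

We begin with the result which involves no boundary conditions.

\begin{proof}[Proof of Theorem~\ref{T3}]
After a translation, the closed $1$-neighborhood $O_1$ of $O$ lies in $\{x_1>0\}$. Apply Proposition~\ref{main} with $s(x)=x_1$, the single chart $\kappa=\mathrm{id}$, and a cutoff $\zeta$ equal to $1$ on $O_1$. Take $k_0$ so large that $\Phi_k^{-1}(O)\subset O_1$ for all $k$. Set
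\[
a_k:=I(\Phi_k^*f_k)=If_{k_0}+\sum_{j=k_0}^{k-1}(A_j+B_j),\qquad u_k:=(a_k,x')\circ\Phi_k^{-1}.
\]
Since $\partial_1a_k=\Phi_k^*f_k$ on $O_1$, we have $\det\nabla u_k=f_k$ in $O$. Moreover, $f_k\to f$ in $L^1(O)$.

For (a), take $\Upsilon$ constant and $\eta_k=k^{-2}$. Then $M_k\leq Ck$, and \eqref{AB} gives
\[
|(A_k+B_k)(x)-(A_k+B_k)(y)|\leq Ck^{n+2}\min\{2^{-k},|x-y|\}.
\]
Hence $a_k$ converges uniformly to a function $a$ with the modulus of continuity in \eqref{loglip}. The map $u:=(a,x')\circ\Phi^{-1}$ satisfies \eqref{loglip}. As $u_k^1\to u^1$ uniformly and the other components converge in $C^1$, we may pass to the limit in \eqref{Det}.

For (b), take $\Upsilon(t)=C\ln^{-q}(e^q+1/t)$, which is admissible, and $\eta_k=k^{-2-\ve}$. Now $M_k\leq C$, so $|\nabla B_k|\leq Ck^{-1-\ve}$ and $|\nabla A_k|\leq Ck^{n+2-q+\ve(n+1)/2}$. Both bounds are summable for small $\ve>0$, and so $u_k$ converges in $C^1$.
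\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Since \eqref{ab} is an open condition, we may assume $\alpha<1$. We shall repeatedly replace $f$ by $\Psi^*f$, where $\Psi$ is a diffeomorphism of $\Ob$ of class at least $C^{1,\beta}$ which fixes $\partial\Omega$ pointwise. This is allowed because, if $v$ solves \eqref{dir} for $\Psi^*f$, then $v\circ\Psi^{-1}$ solves it for $f$.

\step{1}{We may assume that $f$ equals a constant $c_B>0$ on a closed ball $\overline B\subset\Omega$.}

Pick $z\in\Omega$ with $f(z)>0$. In a small ball around $z$, apply Theorem~\ref{teix} with $\gamma=\alpha$ to a density which equals $f/f(z)$ near $z$. Then $(\Psi^{-1})^*f$ belongs to $C^{0,\alpha}(\Ob)$ and equals $f(z)$ near $\Psi(z)$.

Let $B'$ be a smaller ball concentric with $B$, and take $s,X,\Gamma_\tau$ from Lemma~\ref{field}. Define
\[
T_Lh:=\int_0^L\Gamma_\tau^*h\,d\tau,\qquad T:=T_\infty .
\]
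The operator $T$ preserves positivity and is bounded on $C^l(\Ob)$ for $l\leq2$. For $h\in C^1(\Ob)$ we have $-\partial_\tau\Gamma_\tau^*h=\dv((\Gamma_\tau^*h)X)=\Gamma_\tau^*\dv(hX)$, and therefore
\begin{equation}\label{Tid}
\dv((T_Lh)X)=h-\Gamma_L^*h,\qquad\dv((Th)X)=h=T\dv(hX).
\end{equation}

\step{2}{We may assume, in addition, that $Tf>0$ on $\Ob$.}

Write $f=f_+-f_-$. Since $\int f_+>\int f_-$, there is a finite union $F\supset\overline B$ of disjoint closed balls in $\Omega\cap\{f>0\}$ with $\int_Ff>\int f_-$. Choose a smooth $\varphi$ supported in $F$, with $0\leq\varphi\leq f_+$, which is positive at the zeros of $X$ and has $\int\varphi>\int f_-$. By Lemma~\ref{field}(ii), $T\varphi>0$ on $\Ob$. Choose also a smooth $\varrho_0\geq f_-$, vanishing near $F$, with $\int\varrho_0<\int\varphi$.

Let $0\leq\zeta\leq1$ be a smooth nonincreasing function of $s$ which equals $1$ on $\partial\Omega$ and vanishes near $F$. Put
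\[
\psi:=\dv(\zeta\,(T\varphi)X)=(T\varphi)\,X\cdot\nabla\zeta\geq0 .
\]
The divergence theorem and \eqref{Tid} give $\int\psi=\int\varphi$ and $T\psi=\zeta\,T\varphi\leq T\varphi$. Approximating $\psi$ uniformly by smooth functions and multiplying by a constant, we obtain a smooth $\varrho_1\geq0$, vanishing near $F$, with $\int\varrho_1=\int\varrho_0$ and $T\varrho_1<T\varphi$. Pick $\delta>0$ with $T(\varrho_1+\delta)<T\varphi$.

The set $\Omega\setminus F$ is connected. Lemma~\ref{moser} therefore gives $\Psi$, equal to the identity on $F\cup\partial\Omega$, with $\Psi^*(\varrho_0+\delta)=\varrho_1+\delta$. From $f\geq\varphi-\varrho_0-\delta$ we get $\Psi^*f\geq\varphi-\varrho_1-\delta$. Hence $T\Psi^*f>0$.

\step{3}{There are operators $I_\nu$ as in \eqref{Inu} such that every $h\in C(\Ob)$ can be written as}
\begin{equation}\label{dec}
h=\dv(\mu_hX)+e_h,
\end{equation}
{\it where $\mu_h=0$ on $\partial\Omega$, $\supp e_h\subset\overline{B'}$, and}
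\[
\|\mu_h\|_{C^{1,\beta}(\Ob)}\leq C\max_\nu\|I_\nu h\|_{C^{1,\beta}},\qquad\|e_h\|_\infty\leq C\|h\|_\infty .
\]

The $\Gamma$-orbit of any point of $\Ob\setminus B'$ enters $B'$, and $s$ increases strictly along it. By compactness, $\Ob\setminus B'$ is covered by the images of finitely many flow boxes $\kappa_\nu:(\sigma_\nu^-,\sigma_\nu^+)\times D\to\R^n$, where $D$ is a ball in $\R^{n-1}$. Here $s\circ\kappa_\nu=\sigma$ and $\partial_\sigma\kappa_\nu=(X/(X\cdot\nabla s))\circ\kappa_\nu$, and the part of the box with $\sigma$ near $\sigma_\nu^+$ is mapped into $B'$. Choose smooth $z_\nu$, compactly supported in these images, with $\sum z_\nu=1$ on $\Ob\setminus B'$. Put $j_\nu:=|\det\nabla\kappa_\nu|$ and $\zeta_\nu:=j_\nu\,z_\nu\circ\kappa_\nu$. Let $c_\nu(\sigma)$ be a smooth cutoff which equals $1$ on $\supp\zeta_\nu$, vanishes near $\sigma_\nu^+$, and varies only where the box lies in $B'$. On $\Ob$ set
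\[
\mu_h:=\sum_\nu\frac{(c_\nu j_\nu^{-1}I_\nu h)\circ\kappa_\nu^{-1}}{X\cdot\nabla s},
\]
each term being extended by zero outside its box. Computing the divergence in the coordinates $\kappa_\nu$, we find
\[
\dv(\mu_hX)=\sum_\nu z_\nu h+\sum_\nu(c_\nu'j_\nu^{-1}I_\nu h)\circ\kappa_\nu^{-1}.
\]
Since $I_\nu h=0$ for $\sigma=0$, all the claims follow.

\step{4}{We may assume that $f=\dv(\mu X)$, where $\mu\in C^{1,\beta}(\Ob)$ is positive and agrees on $\partial\Omega$ with a positive function $\mu_0\in C^\infty(\Ob)$.}

Extend $f$ to a bounded function in $C^{0,\alpha}(\R^n)$ and apply Corollary~\ref{hold} with a small $\ve$. The map $\Phi$ is the identity off $\Omega$, so it preserves $\Ob$. Choose $L$ with $\|T_Lg-Tg\|_\infty+\|\Gamma_L^*g\|_{C^2}<\ve$. Since $\int_\Omega\dv X>0$, there is a constant $c=O(\ve)$ for which the smooth function $\mu_0:=T_Lg+c$ satisfies $\int_\Omega\dv(\mu_0X)=|\Omega|$. By \eqref{Tid},
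\[
h:=\Phi^*f-\dv(\mu_0X)=(\Phi^*f-g)+\Gamma_L^*g-c\dv X .
\]
Thus $\int_\Omega h=0$, and both $\|h\|_\infty$ and $\|I_\nu h\|_{C^{1,\beta}}$ are $O(\ve)$. With $\mu:=\mu_0+\mu_h$, formula \eqref{dec} becomes
\[
\Phi^*f=\dv(\mu X)+e_h .
\]
Both $\mu_0$ and $\mu$ equal $Tf+O(\ve)$, so they are positive for small $\ve$.

The function $e:=(\Phi^{-1})^*e_h$ is of class $C^{0,\beta}$ and has integral zero. For small $\ve$ it is compactly supported in $B$ and $|e|<c_B$. Theorem~\ref{teix} gives a $C^{1,\beta}$ diffeomorphism $\Psi$, equal to the identity off $B$, with $\det\nabla\Psi=1-e/c_B$. Then $\Psi^*f=f-e$, and so $(\Psi\circ\Phi)^*f=\dv(\mu X)$.

\step{5}{Solution of the problem for $f=\dv(\mu X)$.}

Fix $\delta>0$ so small that $\Omega':=\{s>-\delta\}$ is obtained from $\Omega$ by adding a collar, on whose closure $X\cdot\nabla s<0$ and to which $\mu_0$ extends as a smooth positive function. For large $N$ set
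\[
Z:=e^{-Ns}\mu_0X,\qquad\varrho:=\dv Z=e^{-Ns}\mu_0\,(-NX\cdot\nabla s+b),\qquad b:=\mu_0^{-1}\dv(\mu_0X).
\]
At the zeros of $X$ we have $b=\dv X>0$. Hence $\varrho>0$ on $\overline{\Omega'}$ for large $N$. Moreover, $\int_\Omega\varrho=|\Omega|$, while the integral of $\varrho$ over each component of the collar tends to infinity with $N$.

Let $\phi_\tau$ be the flow of $Z/\varrho$ and let $\lambda:=e^{Ns}\mu/\mu_0$. We claim that, for large $N$,
\[
v(x):=\phi_{\ln\lambda(x)}(x)
\]
is a well-defined map from $\Ob$ into $\Omega'$. Backward orbits stay in $\Ob$. Along a forward orbit, $d\tau=(-NX\cdot\nabla s+b)\,d\sigma$, where $\sigma$ is the time parameter of $X$. Since $b>0$ near the zeros, Lemma~\ref{field}(ii) gives $\int b\,d\sigma\geq-C$, with $C$ independent of $N$ and of the orbit. So the orbit of $x$ cannot reach $\partial\Omega'$ before time $Ns(x)+N\delta-C$. This exceeds $\ln\lambda(x)$ for large $N$, which proves the claim.

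The map $v$ is of class $C^{1,\beta}$, and it is the identity on $\partial\Omega$, where $\lambda=1$. Consider the $(n-1)$-form $\varpi:=\iota_Z\,dx$. We have $d\varpi=\varrho\,dx$ and $\iota_Z\varpi=0$, so the pullback of $\varpi$ by $(x,\tau)\mapsto\phi_\tau(x)$ is $e^\tau\varpi$. The pullback of $\varpi$ by $v$ is therefore $\lambda\varpi=\iota_{\mu X}dx$. Taking exterior derivatives, we obtain
\begin{equation}\label{vrho}
v^*\varrho=\dv(\mu X)=f .
\end{equation}

It remains to find a smooth $W:\overline{\Omega'}\to\R^n$ with $\det\nabla W=\varrho$ which is the identity on $\partial\Omega$. By \eqref{vrho}, $u:=W\circ v$ then solves \eqref{dir}. In each component $\mathcal C$ of the collar, pick a small patch along $\partial\Omega'$ in which, after a rotation, $\Omega'=\{x_1<\psi(x')\}$. Let $\pi(x):=\pi_1(x')\pi_2(x_1-\psi(x'))$ be a nonzero smooth function on $\overline{\Omega'}$ supported in this patch, with $\pi_1,\pi_2,\pi_2'\geq0$. For $t\geq0$ the map $x+t\pi(x)e_1$ has Jacobian $1+t\partial_1\pi\geq1$. A suitable choice of $t$ makes the integral of this Jacobian over $\mathcal C$ equal to $\int_{\mathcal C}\varrho$, which exceeds $|\mathcal C|$ for large $N$.

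Doing this in each component, we get a smooth map $W_0$, equal to the identity on $\Ob$, whose Jacobian is positive and has the same integral as $\varrho$ over $\Omega$ and over each $\mathcal C$. Lemma~\ref{moser}, with $\Sigma=\partial\Omega\cup\partial\Omega'$, gives $\Psi$ with $\Psi^*\det\nabla W_0=\varrho$. Take $W:=W_0\circ\Psi$.
\end{proof}

\section{The loss of regularity: proof of Theorem~\ref{T2}}\label{S5}

If $u$ solves \eqref{jac} in the plane, then $u^1$ is recovered by integrating $f$ along the level curves of $u^2$. We construct data for which such integrals are rough along every family of curves of class $C^{1,\beta}$. Let $\mathcal Y_\beta$ be the set of $Y\in C^{1,\beta}([0,1]^2)$, with variables $(x,t)$, such that
\[
|Y|\leq2,\qquad|\partial_xY|\leq\tfrac12,\qquad|\partial_tY-1|\leq\tfrac12,\qquad[\nabla Y]_{C^{0,\beta}}\leq1 .
\]

\begin{proposition}\label{rough}
Let $\alpha\in(0,1]$, $\beta\in(\alpha/2,1)$ and $\Lambda>0$. There is $F\in C_c^\infty((0,1)\times(-3,3))$ with $\|\partial_yF\|_{C^{0,\alpha}}\leq1$ such that, for every $Y\in\mathcal Y_\beta$, the function $t\mapsto\int_0^1F(x,Y(x,t))\,dx$ has norm at least $\Lambda$ (possibly infinite) in $C^{2,\beta}([0,1])$.
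\end{proposition}

We shall use Gaussian concentration \cite{Le}. If $\Xi$ is the supremum of a bounded separable centered Gaussian process whose variances are at most $\sigma^2$, then
\begin{equation}\label{conc}
\mathbb P(|\Xi-\E\,\Xi|>\lambda)\leq2e^{-\lambda^2/(2\sigma^2)}.
\end{equation}
In particular, the mean of the maximum of $M$ such suprema exceeds the largest of their means by at most $C\sigma\sqrt{\ln(2M)}$.

\begin{proof}
Let $\kappa_0:=\min\{\beta,(1-\beta)/(2\beta)\}\leq1/2$. Then $(1+\kappa_0)\beta/(1+\beta)=\min\{\beta,1/2\}>\alpha-\beta$. Fix $0<\kappa<\gamma<\gamma'<\kappa_0$ such that
\begin{equation}\label{kap}
(1+\kappa)\beta/(1+\beta)>\alpha-\beta .
\end{equation}

\step{1}{A random function.}
Let $q$ be a large absolute integer, to be fixed in Step~3. For an integer $d\to\infty$ put
\[
\ell:=(2qd)^{-1/\beta},\qquad r:=\ell/d,\qquad L:=\lceil d^{2\kappa}\rceil .
\]
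Divide the indices $0\leq j<2qdL$ into $L$ consecutive blocks of length $2qd$. In each block let the slopes $m_j$ increase from $-1$ in steps of $1/(qd)$. Put $x_j:=j\ell$. Since $1+2\kappa<1/\beta$, the intervals $[x_j,x_j+\ell]$ lie in $[0,1]$ for large $d$.

Let $G_j$ be independent copies of a real stationary centered Gaussian process $G$ on $\R$ whose spectral density $\rho\not\equiv0$ is smooth and supported in $\{1\leq|\xi|\leq2\}$. Its paths are entire, and $\E\sup_{\mathcal J}|G^{(k)}|\leq C_{\mathcal J}2^k$ on bounded intervals $\mathcal J$. Fix $\chi\in C_c^\infty(0,1)$ with $\chi\geq0$ and $\int\chi=1$, and define
\[
F_0(x,y):=\sum_j\chi\Big(\frac{x-x_j}\ell\Big)\,G_j\Big(\frac{y-m_j(x-x_j)}r\Big).
\]
By \eqref{conc}, applied on polynomially many unit intervals, with probability tending to $1$ we have
\begin{equation}\label{F0}
|\nabla^lF_0|\leq Cr^{-l}\ln d\qquad\text{for }|y|\leq3,\quad l=0,1,2 .
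\end{equation}

For $Y\in\mathcal Y_\beta$ let $V(Y)\in\R^{d+1}$ have entries $\ell^{-1}\int_0^1F_0(x,Y(x,ir))\,dx$, $0\leq i\leq d$. Then $V(Y)=\sum_jv_j(\phi_j)$, where
\[
v_j(\phi):=\Big(\int\chi(x)\,G_j(\phi(x,i/d))\,dx\Big)_{0\leq i\leq d},\qquad
\phi_j(x,\tau):=\frac{Y(x_j+\ell x,\ell\tau)-m_j\ell x}{r}.
\]
Since $\ell^{1+\beta}/r=1/(2q)$, Taylor's formula gives, on $[0,1]^2$,
\begin{equation}\label{phase}
\phi_j(x,\tau)=c_j+n_jx+p_jd\,\tau+R_j(x,\tau),\qquad\|R_j\|_{C^{1,\beta}}\leq C/q,
\end{equation}
where $|c_j|\leq2/r$, $p_j\in[\frac12,\frac32]$ and $n_j=d\,(\partial_xY(x_j,0)-m_j)$. Within a block we have $\frac1{2q}\leq n_j-n_{j+1}\leq\frac3{2q}$, and $n_j$ changes sign. So each block has a first index $j_*$ with $|n_{j_*}|\leq1/q$. Writing $\delta_j:=|j-j_*|$ within the block, we get $1+|n_j|\geq c(1+\delta_j)$ with $c=c(q)>0$.

Rounding the coefficients in \eqref{phase}, we see that each $\phi_j$ has the form
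\begin{equation}\label{round}
\phi(x,\tau)=K_0+Nx+K\tau+R(x,\tau),\qquad|K_0|\leq3/r,\quad|N|\leq2d,\quad d/3\leq K\leq2d,
\end{equation}
with integers $K_0,N,K$, where $1+|N|\geq c(1+\delta_j)$. After an extension, $R$ belongs to a fixed ball $\mathcal R$ of $C^{1,\beta}(\R^2/(2\mathbb Z)^2)$.

\step{2}{For fixed integers as in \eqref{round} and every unit vector $\psi\in\R^{d+1}$,}
\begin{equation}\label{one}
\E\sup_{R\in\mathcal R}|\la v_j(\phi),\psi\ra|^2\leq C(1+|N|)^{-1-2\gamma}.
\end{equation}
{\it Moreover, if $\phi'$ has the same integers and remainder $R'\in\mathcal R$, then}
\begin{equation}\label{two}
\E\,|\la v_j(\phi)-v_j(\phi'),\psi\ra|^2\leq C\|R-R'\|^2_{C^{1,\gamma'}} .
\end{equation}

Expanding $G_j$ in a Taylor series gives $\la v_j(\phi),\psi\ra=\sum_k\mathcal L_k(R^k)/k!$, where
\[
\mathcal L_k(b):=\sum_i\psi_i\int\chi(x)\,b(x,i/d)\,G_j^{(k)}(K_0+Nx+Ki/d)\,dx .
\]
For the exponentials $e_{\mu\nu}(x,\tau):=e^{\mathrm i\pi(\mu x+\nu\tau)}$, $\mu,\nu\in\mathbb Z$, we have
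\[
\E|\mathcal L_k(e_{\mu\nu})|^2=\int\rho(\xi)\,\xi^{2k}\,|\widehat\chi(\pi\mu+N\xi)|^2\,\Big|\sum_i\psi_ie^{\mathrm i(\pi\nu+K\xi)i/d}\Big|^2d\xi .
\]
Since $K/d\in[\frac13,2]$, Parseval's identity bounds the integral of the last factor over $\supp\rho$ by a constant. Since $\widehat\chi$ decays rapidly, for $|\xi|\geq1$ we also have
\[
\sum_\mu(1+|\mu|+|\nu|)^{-2-2\gamma}|\widehat\chi(\pi\mu+N\xi)|^2\leq C(1+|N|+|\nu|)^{-2-2\gamma}.
\]
Summing in $\nu$, we find that the norm of $\mathcal L_k$ as a functional on the periodic Sobolev space $H^{1+\gamma}$ satisfies $\E\|\mathcal L_k\|^2\leq C4^k(1+|N|)^{-1-2\gamma}$. Finally, $C^{1,\gamma'}$ is an algebra which embeds in $H^{1+\gamma}$. Hence $\|R^k\|_{H^{1+\gamma}}\leq C^{k+1}$ and $\|R^k-(R')^k\|_{H^{1+\gamma}}\leq C^k\|R-R'\|_{C^{1,\gamma'}}$. Summation in $k$ gives \eqref{one} and \eqref{two}.

\step{3}{Let $\Delta:\R^{d+1}\to\R^{d-2}$ be the third difference operator, which has norm at most $8$. There are $c_1,c_2>0$ such that, for each fixed $Y\in\mathcal Y_\beta$ and all large $d$,}
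\begin{equation}\label{small}
\mathbb P\big(|\Delta V(Y)|<c_1\sqrt{Ld}\,\big)\leq2e^{-c_2d}.
\end{equation}

For $j=j_*$, \eqref{phase} gives $\phi_j(x,i/d)=c_j+p_ji+O(1/q)$. The variance of each entry of $\Delta v_j(\phi_j)$ is therefore
\[
\int\rho(\xi)\,\big|(e^{\mathrm i\xi p_j}-1)^3+O(1/q)\big|^2\,d\xi .
\]
On $\supp\rho$ we have $|\xi p_j|\in[\frac12,3]$. We fix $q$ so large that this variance is bounded below by a positive constant. By independence, $\E|\Delta V(Y)|^2\geq cLd$. On the other hand, \eqref{one} gives $\E\la V(Y),\psi\ra^2\leq C\sum_j(1+\delta_j)^{-1-2\gamma}\leq CL$ for unit $\psi$. So \eqref{conc} applies to $|\Delta V(Y)|$ with $\sigma^2=CL$. It shows first that $\E|\Delta V(Y)|\geq c\sqrt{Ld}$, and then that \eqref{small} holds.

\step{4}{With probability tending to $1$, one has $|\Delta V(Y)|\geq\frac12c_1\sqrt{Ld}$ for all $Y\in\mathcal Y_\beta$ simultaneously.}

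Let $A$ be large and $\ve$ small, both independent of $d$. Partition $\mathcal R$ into finitely many sets of diameter at most $\ve$ in $C^{1,\gamma'}$. Attach to each $Y$ a label which records the index $j_*$ in each block and, for each $j$ with $\delta_j\leq A$, the integers in \eqref{round} and the set of the partition containing $R$. The labels are not random. There are at most $\exp(C_{A,\ve}L\ln d)=e^{o(d)}$ of them, because $2\kappa<1$.

Fix a label, a representative $Y_0$ of it, and a unit vector $\psi$. Let
\[
\Xi:=\sup\big\{\la V(Y)-V(Y_0),\psi\ra:\ Y\text{ has the label of }Y_0\big\}.
\]
Use \eqref{two} for $\delta_j\leq A$ and \eqref{one} for $\delta_j>A$. By independence, the variances of this process are at most $CL(A\ve^2+A^{-2\gamma})$. To bound the mean, take the supremum in each summand separately. There are polynomially many triples of integers in \eqref{round}, so \eqref{one} and the remark after \eqref{conc} give
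\[
\E\,\Xi\leq C\sqrt{\ln d}\,\sum_j(1+\delta_j)^{-1/2-\gamma}\leq CL\,d^{1/2-\gamma}\sqrt{\ln d}=o\big(\sqrt{Ld}\,\big),
\]
where we used $\kappa<\gamma<1/2$. Choosing first $A$ and then $\ve$, we deduce from \eqref{conc} that
\[
\mathbb P\big(\Xi>c_1\sqrt{Ld}/32\big)\leq2e^{-3d}
\]
for large $d$. The unit sphere of $\R^{d+1}$ has a $\frac12$-net with at most $5^{d+1}$ points. A union bound over this net and over the labels shows that, with probability tending to $1$, we have $|V(Y)-V(Y_0)|\leq c_1\sqrt{Ld}/16$ for every $Y$ and its representative $Y_0$. Applying \eqref{small} to all the representatives proves the claim.

\step{5}{Conclusion.}

Fix an outcome for which \eqref{F0} and Step~4 hold. Let $\zeta\in C_c^\infty(-3,3)$ equal $1$ on $[-2,2]$, and put $F:=c\,r^{1+\alpha}(\ln d)^{-1}\zeta(y)F_0$. For a small constant $c>0$, \eqref{F0} gives $\|\partial_yF\|_{C^{0,\alpha}}\leq1$. For each $Y\in\mathcal Y_\beta$, some entry of $\Delta V(Y)$ has size at least $\frac12c_1\sqrt L$. A third difference with step $r$ is at most $Cr^{2+\beta}$ times the $C^{2,\beta}$ norm. Hence the norm in the statement is at least a constant times
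\[
r^{1+\alpha}(\ln d)^{-1}\,\ell\sqrt L\;r^{-2-\beta}\geq r^{\alpha-\beta}d^{1+\kappa}/\ln d .
\]
Since $r$ is comparable to $d^{-(1+\beta)/\beta}$, this tends to infinity by \eqref{kap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $(\beta_i,\mathcal O_i)$ be a sequence in which each pair consisting of a rational number in $(\alpha/2,1)$ and a rotation by a rational angle occurs infinitely often. Put $z_i:=(2^{-i},0)$ and $\lambda_i:=2^{-i-5}$. Let $F_i$ be given by Proposition~\ref{rough} with $\beta=\beta_i$ and $\Lambda=\lambda_i^{-3}$. Fix a smooth $\varphi$ supported in the unit disc with $\varphi(0)=1$, and set
\[
f(z):=\sum_{i\geq1}\lambda_i^2\,(\partial_yF_i)\big(\mathcal O_i^{-1}(z-z_i)/\lambda_i\big)+\sum_{i\geq1}\frac{\lambda_i^\alpha}{i}\,\varphi\big((z+z_i)/\lambda_i\big).
\]
The terms are supported in the disjoint discs of radius $6\lambda_i$ around the points $\pm z_i$. It follows that $f\in C^{0,\alpha}$, and that $f\in C^1$ if $\alpha=1$.

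Suppose that $u\in C^{1,\beta}$ solves \eqref{jac} near the origin, where we may take $\beta\in(\alpha/2,1)$ rational. If $\nabla u(0)=0$, then $|f(z)|\leq C|z|^{2\beta}$, which fails at $z=-z_i$ for large $i$. After composing $u$ with a linear map of determinant $1$, we may thus assume $|\nabla u^2(0)|=1$. Consider large $i$ such that $\beta_i=\beta$ and $|\mathcal O_i^{-1}\nabla u^2(0)-e_2|<1/100$. On $[-4,4]^2$ define
\[
(a,b)(z):=\big(u(z_i+\lambda_i\mathcal O_iz)-u(z_i)\big)/\lambda_i .
\]
Then $\det\nabla(a,b)=\lambda_i^2\partial_yF_i$ and $\|a\|_{C^{1,\beta}}\leq C$. Also $b(0)=0$, $|\nabla b-e_2|\leq1/50$, and $[\nabla b]_{C^{0,\beta}}\to0$ as $i\to\infty$. For large $i$, the equation $b(x,Y(x,t))=t$ therefore defines a function $Y\in\mathcal Y_\beta$. Differentiating this equation, we find
\[
\partial_x\big[a(x,Y(x,t))\big]=\big(\det\nabla(a,b)\big)(x,Y(x,t))\,\partial_tY=\lambda_i^2\,\partial_t\big[F_i(x,Y(x,t))\big].
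\]
Hence $S(t):=\int_0^1F_i(x,Y(x,t))\,dx$ satisfies $\lambda_i^2S'(t)=a(1,Y(1,t))-a(0,Y(0,t))$. Since also $|S|\leq6$, we get $\|S\|_{C^{2,\beta}}\leq C\lambda_i^{-2}$. For large $i$ this contradicts $\|S\|_{C^{2,\beta}}\geq\lambda_i^{-3}$.
\end{proof}

\end{document}
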